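\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{thm}[lemma]{Theorem}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\E{\mathbb{E}}
\def\L{\mathcal{L}}
\def\N{\mathcal{N}}
\def\P{\mathcal{P}}
\def\Y{\mathcal{Y}}
\def\1{\mathbf{1}}
\def\e{\mathbf{e}}

\title{Poisson statistics for finite Bernoulli convolutions, shrinking targets and recurrence}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that for Lebesgue almost every $\lambda\in(1/2,1)$ the $2^n$ numbers $\sum_{j<n}w_j\lambda^j$, $w_j\in\{0,1\}$, are locally distributed like a Poisson process as $n\to\infty$. In particular their normalised spacings are exponentially distributed, as conjectured by Benjamini and Solomyak.

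This gives exact limit laws, at the critical scale, for the shrinking target problem and for recurrence in the overlapping iterated function system $\{\lambda x,\lambda x+1\}$. The main new idea is that two estimates on pairs of points determine the statistics of every order.
\end{abstract}

\section{Introduction}

\subsection{Counting forward trajectories}
Fix $\lambda\in(1/2,1)$. The maps $S_0(x)=\lambda x$ and $S_1(x)=\lambda x+1$ form an overlapping iterated function system with attractor $X=[0,\frac1{1-\lambda}]$. Put $T_i=S_i^{-1}$. For a word $w=(w_0,\dots,w_{n-1})$ in $\Sigma_n=\{0,1\}^n$, let $T_w=T_{w_{n-1}}\circ\cdots\circ T_{w_0}$. Of the $2^n$ images $T_w(x)$ of a point, on average about $(2\lambda)^n$ lie in $X$. The critical scale for these images is therefore $(2\lambda)^{-n}$. Baker and Koivusalo \cite{BK} asked what extreme behaviour appears when all forward trajectories are taken into account. We address the following precise form of their question.
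\begin{center}
At the critical scale, do the images of a typical point behave like independent random points?
\end{center}
We show that they do, for almost every $\lambda$. We first describe the background.

\subsection{Bernoulli convolutions}
Write $w(\lambda)=\sum_{j<n}w_j\lambda^j$, so that $T_w(x)=\lambda^{-n}(x-w(\lambda))$. Our question thus concerns the points $w(\lambda)$ at scale $2^{-n}$. The uniform measure on these points is called a finite Bernoulli convolution. As $n\to\infty$ it converges to the Bernoulli convolution $\nu_\lambda$, the law of $\sum_{j\ge0}w_j\lambda^j$ with independent fair digits.

Solomyak \cite{Sol} proved that $\nu_\lambda$ has a density $f_\lambda\in L^2$ for almost every $\lambda$. Stronger regularity was obtained by Peres and Schlag \cite{PS} and by Shmerkin \cite{Shm}. Such results describe the points $w(\lambda)$ down to scales near $\lambda^n$, which is exponentially larger than their mean spacing.

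\subsection{Spacings}
The finer statistics were studied by Benjamini and Solomyak \cite{BS}. On the basis of numerical experiments they conjectured that, for typical $\lambda$, the suitably rescaled points have Poissonian spacings. They proved bounds for the pair correlation function, averaged over the parameter, which rule out attraction and repulsion on average. They also showed that certain algebraic parameters behave quite differently.

If the numbers $\lambda^j$ are replaced by independent random weights, Poisson statistics are a theorem of Borgs, Chayes, Mertens and Nair \cite{BCMN}. With a single random parameter the problem is much harder, because a $k$-point correlation imposes $k-1$ conditions on one variable. The full Poisson law is known for almost all dilates of a lacunary sequence modulo one \cite{RZ}. For $\alpha n^2$ modulo one the pair correlation is understood \cite{RS}, but the spacing distribution is a well known open problem.

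\subsection{Shrinking targets and recurrence}
The metric theory of overlapping systems was developed by Baker \cite{Bak1,Bak2}. For affine systems with typical translations, Baker and Koivusalo \cite[Theorem 2.3]{BK} considered the set of points having an $n$-th image in a target of critical size. They proved that its measure has positive upper limit, and obtained the same conclusion for recurrence. For the system $\{S_0,S_1\}$ they proved a full measure recurrence theorem when $1/\lambda$ is a Garsia number \cite[Theorem 2.5]{BK}. For almost every $\lambda$ we will determine the limit of this measure, and the limiting law of the number of hits.

\section{Statements of results}
Let $\L$ denote Lebesgue measure. For $x\in\R$ and $W\subset\R$ put
\[
\N_n(x,W)=\{w\in\Sigma_n: w(\lambda)\in x+2^{-n}W\},\qquad N_n(x,W)=\#\N_n(x,W).
\]

\begin{thm}\label{main}
For Lebesgue almost every $\lambda\in(1/2,1)$ the following holds. For every Borel set $W\subset\R$ of finite measure, every integer $k\ge0$ and every $g\in L^1(\R)$,
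\begin{equation}\label{poisson}
\lim_{n\to\infty}\int_{\{x:\,N_n(x,W)=k\}}g(x)\,dx=\int g(x)\,\frac{(\L(W)f_\lambda(x))^k}{k!}\,e^{-\L(W)f_\lambda(x)}\,dx .
\end{equation}
\end{thm}

By Kallenberg's convergence criterion \cite{Kal}, this says that if $x$ is random with an absolutely continuous law, then the point process $\{2^n(w(\lambda)-x)\}_{w\in\Sigma_n}$ converges in distribution to a Poisson process of intensity $f_\lambda(x)$.

The next statement is the conjecture of Benjamini and Solomyak. Let $x_1\le\dots\le x_{2^n}$ be the points $w(\lambda)$ in increasing order, and let $F_\lambda$ be the distribution function of $\nu_\lambda$.

\begin{thm}\label{spacings}
For Lebesgue almost every $\lambda\in(1/2,1)$ and every $t>0$,
\[
\lim_{n\to\infty}\frac{\#\{i<2^n:\ F_\lambda(x_{i+1})-F_\lambda(x_i)>t2^{-n}\}}{2^n}=e^{-t}.
\]
\end{thm}

Our last result answers the question posed in the introduction.

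\begin{thm}\label{targets}
For Lebesgue almost every $\lambda\in(1/2,1)$ and every sequence $(y_n)$ in $X$, the limit \eqref{poisson} remains true when $N_n(x,W)$ is replaced by either of
\[
\#\{w\in\Sigma_n:T_w(x)\in y_n+(2\lambda)^{-n}W\},\qquad \#\{w\in\Sigma_n:T_w(x)\in x+(2\lambda)^{-n}W\}.
\]
In particular, for every $t>0$,
\[
\lim_{n\to\infty}\L\Big(\Big\{x\in X:\min_{w\in\Sigma_n}|T_w(x)-y_n|\le \frac t{(2\lambda)^{n}}\Big\}\Big)=\int(1-e^{-2tf_\lambda(x)})\,dx,
\]
and the same holds with $x$ in place of $y_n$.
\end{thm}

\begin{remark}
We do not compute higher correlations by integrating over $\lambda$. Instead we use an exact symmetry. If several words share a digit, changing that digit translates all of the corresponding points by the same amount. We use this to move a cluster of points away from a further point, and then remove the cluster by two applications of the Cauchy--Schwarz inequality. The second step is the four-cycle argument for quasirandom graphs \cite{CGW}. The outcome is an identity of Stein--Chen type \cite{Chen}, which forces the Poisson law. Only the estimates for pairs use an average over $\lambda$. To prove them on all of $(1/2,1)$, where transversality fails, we use a maximal estimate of Zahl \cite{Zahl}.
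\end{remark}

\begin{remark}
The theorems assert convergence in distribution. We do not prove convergence of the correlation functions themselves, which could be affected by very rare large clusters. We also obtain no rate and no explicit value of $\lambda$.
\end{remark}

Section \ref{prelim} fixes notation and records the results we quote. Section \ref{basic} describes parameters for which the conclusions fail. In Section \ref{criterion} we reduce Theorem \ref{main} to two conditions on pairs, and in Section \ref{verify} we verify them. Theorems \ref{spacings} and \ref{targets} are deduced in Section \ref{last}.

\section{Preliminaries}\label{prelim}

\subsection{Notation}
Throughout, $\delta=2^{-n}$, limits are taken as $n\to\infty$, and the index $n$ is usually omitted. We use $\ll$, $\asymp$ and $O(\cdot)$ in the usual way. The symbol $\E$ with a subscript denotes the uniform average over that variable.

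A \emph{position} is an element of $\{0,\dots,n-1\}$. We identify a vector $u\in\R^n$ with the polynomial $u(\lambda)=\sum u_j\lambda^j$, whose derivative is written $\partial u$. A set of positions is identified with its indicator vector, and $\e_j$ is the indicator of $\{j\}$. Put $\chi_l(w)=(-1)^{w_l}$. The \emph{bias} of a tuple of words is
\[
\beta(w^1,\dots,w^k)=\E_l\,\chi_l(w^1)\cdots\chi_l(w^k).
\]
For every $\mathcal A\subset\Sigma_n$ we have
\begin{equation}\label{mean}
\int\#(\N(x,W)\cap\mathcal A)\,dx=\L(W)\,\delta\,\#\mathcal A .
\end{equation}
In particular $\L(\{x:N(x,W)>M\})\le\L(W)/M$.

\subsection{Technical results}

\begin{thm}\label{regular}
Let $L\ge2$, and let $\nu'_\lambda$ be the law of $\sum_{L\nmid j}w_j\lambda^j$. For almost every $\lambda\in(1/2,1)$:
\begin{enumerate}
\item $f_\lambda$ belongs to the Sobolev space $H^\gamma(\R)$ for some $\gamma>0$.
\item If $2^{L-1}\lambda^L>1$, then for every $\epsilon>0$ there is $C_\epsilon$ such that $\nu'_\lambda(B(x,r))\le C_\epsilon r^{1-\epsilon}$ for all $x$ and $r\le1$.
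\end{enumerate}
\end{thm}
The first statement is due to Peres and Schlag \cite{PS}. The second follows from Shmerkin's \cite[Theorem 1.11 and Lemma 1.7]{Shm}, since $\nu'_\lambda$ is a homogeneous self-similar measure with exponential separation for almost every $\lambda$. As $\nu'_\lambda$ is a convolution factor of $\nu_\lambda$, the same bound holds for $\nu_\lambda$.

Let $\mathcal F$ be the set of polynomials of degree at most $q$ with coefficients bounded by a fixed constant. Balls in $\mathcal F$ refer to the maximum norm of the coefficients. The following is the polynomial case of \cite[Theorem 1.7]{Zahl}.

\begin{thm}[Zahl]\label{zahl}
For every $\epsilon>0$ there is $\eta>0$ such that the following holds for small $\Delta>0$. Suppose $p_1,\dots,p_M\in\mathcal F$, and each ball of radius $r\ge\Delta$ contains at most $\Delta^{-\eta}r/\Delta$ of them. Then the function $(t,x)\mapsto\#\{i:|p_i(t)-x|\le\Delta\}$ has norm at most $\Delta^{-\epsilon}$ in $L^{1+1/q}([-1,1]\times\R)$.
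\end{thm}

\begin{lemma}\label{zahlmeasure}
Let $A\ge1$ and let $\mu$ be a probability measure on $\mathcal F$ which gives mass at most $Ar$ to each ball of radius $r\ge\Delta$. Then for every $\epsilon>0$,
\[
\big\|\Delta^{-1}\mu(\{p:|p(t)-x|\le\Delta\})\big\|_{L^{1+1/q}([-1,1]\times\R)}\ll_\epsilon A\Delta^{-\epsilon}.
\]
\end{lemma}
\begin{proof}
This is trivial if $A\Delta\ge1$. Otherwise draw $\lceil1/(A\Delta)\rceil$ independent samples from $\mu$. A ball of radius $r\ge\Delta$ contains on average at most $2r/\Delta$ of them. By Chernoff's inequality and a union bound over polynomially many balls, the hypothesis of Theorem \ref{zahl} fails with probability at most $\Delta^2$. On that event the norm in Theorem \ref{zahl} is $O(1/\Delta)$. Now take expectations and use Minkowski's inequality.
\end{proof}

\begin{lemma}\label{order}
Let $I\subset(1/2,1)$ be a compact interval and $D\ge1$. There are $K,c,\eta_1>0$ with the following properties, where $P$ ranges over non-zero vectors with entries in $\frac12\Z\cap[-D,D]$.
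\begin{enumerate}
\item If the first non-zero entry of $P$ is at position $j$, then $\max_{i\le K}|\partial^iP(\lambda)|\ge cn^{-K}\lambda^j$ for all $\lambda\in I$.
\item Outside a set of $\lambda\in I$ of measure $O(e^{-cn})$, every $P$ with at most $2\eta_1n$ non-zero entries satisfies $|P(\lambda)|>n\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
The power series $G$ with such coefficients and $G(0)\ne0$ form a compact family of non-zero analytic functions on the unit disc. Hence $\max_{i\le K}|\partial^iG|\gg1$ on $I$ for some $K$. Writing $P=\lambda^jG$, the Leibniz rule gives the first statement.

The same lower bound gives the standard sublevel estimate $\L(\{\lambda\in I:|G(\lambda)|\le s\})\ll s^{1/K}$. If $|P(\lambda)|\le n\delta$ then $|G(\lambda)|\le n(2\min I)^{-n}$, which happens on an exponentially small set. The exponential growth rate of the number of vectors with at most $2\eta_1n$ non-zero entries tends to $0$ with $\eta_1$. A union bound gives the second statement.
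\end{proof}

\section{Basic results}\label{basic}
Exceptional parameters cannot be avoided in Theorem \ref{main}. The points may coincide too often, or they may be too well separated. Recall that a Garsia number is an algebraic integer in $(1,2)$ of norm $\pm2$ whose conjugates lie outside the closed unit disc.

\begin{thm}
Suppose that $\lambda$ is a root of a non-zero polynomial with coefficients in $\{-1,0,1\}$, or that $1/\lambda$ is a Garsia number. Then there is no probability density $f_\lambda$ for which \eqref{poisson} holds for all $W,k,g$.
\end{thm}
\begin{proof}
In the first case two distinct words of some length $m$ have the same value. So there are at most $2^m(2^m-1)^{n/m}=o(2^n)$ distinct points $w(\lambda)$, and $\L(\{x:N(x,[0,1])\ge1\})\to0$. In the second case distinct words satisfy $|w(\lambda)-w'(\lambda)|\gg2^{-n}$ by \cite{Gar}. So $N(x,W)\le1$ when $W$ is a short interval. Either conclusion contradicts \eqref{poisson}.
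\end{proof}

\section{From pairs to the Poisson law}\label{criterion}
In this section $\lambda$ is fixed and $\nu_\lambda$ has a density $f$. Given $W$, put $\tau=\L(W)f$ and $N(x)=N(x,W)$. For a set $a$ of positions, let $N_a(x)$ be the number of $w\in\N(x,W)$ that vanish on $a$. When $\#a=2$, put
\[
\overline N_a(x)=4\,\E_b\,N_{a\cup b}(x+b(\lambda)),
\]
where $b$ ranges over the two-element sets of positions disjoint from $a$. Consider the following two conditions.

\begin{itemize}
\item[(C1)] For all $D\ge1$ and $\eta>0$ there is $\eta_0>0$ such that all but $o(2^n)$ words $w$ have the following property. Let $w'\in\Sigma_n$, and let $s$ have entries in $\frac12\Z\cap[-D,D]$, at most $\eta_0n$ of them non-zero. If $P=w-w'-s$ is non-zero and $|P(\lambda)|\le n\delta$, then $|\beta(w,w')|\le\eta$.
\item[(C2)] Whenever $W$ is a finite union of bounded intervals with rational endpoints, $\E_a\|\overline N_a-\tau/4\|_{L^1}\to0$, the average being over two-element sets $a$.
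\end{itemize}
The first says that nearby points come from words that agree in about half of their digits. The second is a law of large numbers over roughly $n^2$ translated windows.

\begin{prop}\label{crit}
If {\rm(C1)} and {\rm(C2)} hold, then so does \eqref{poisson}, for all $W$, $k$ and $g$.
\end{prop}

We assume both conditions for the rest of the section. The first step is to extend (C1) from pairs to arbitrary tuples.

\begin{lemma}\label{generic}
Fix $k,D,R\ge1$ and $\eta>0$. Let $s^1,\dots,s^k\in\Z^n$ have $\ell^1$ norm at most $D$. Let $Z$ be the set of $x$ for which there are words $w^i\in\N(x+s^i(\lambda),[-R,R])$ such that the vectors $w^i-s^i$ are distinct and $|\beta(w^1,\dots,w^k)|>\eta$. Then $\L(Z)\to0$, uniformly in the $s^i$.
\end{lemma}
\begin{proof}
By \eqref{mean}, the set of $x$ whose window meets a given set of $o(2^n)$ words has measure $o(1)$. So the case $k=1$ follows from the law of large numbers, and the case $k=2$ follows from (C1) with $s=s^1-s^2$.

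Let $k\ge3$, and assume the lemma for all smaller $k$ and all $D,\eta$. For each $x\in Z$ choose a tuple as in the statement, and write $\beta$ for its bias. Let $\eta'>0$ be sufficiently small. After discarding a set of measure $o(1)$, every proper non-empty subtuple has bias at most $\eta'$ in absolute value. Expanding in characters, we see that a pattern $\omega\in\{0,1\}^k$ occurs as $(w^1_l,\dots,w^k_l)$ for a proportion
\begin{equation}\label{pattern}
2^{-k}\big(1+(-1)^{\omega_1+\dots+\omega_k}\beta\big)+O(\eta')
\end{equation}
of the positions $l$.

\medskip\noindent\textbf{Step 1. Two reductions.}
Suppose $k=3$. Complementing every digit reflects the configuration and changes the signs of the $s^i$ and of $\beta$. It is therefore enough to treat those $x$ for which $\beta>0$.

Suppose $k=4$. Let $\eta_0<1/100$ be given by (C1) for the parameters $2D+1$ and $1/4$. We claim that the $x$ with $\beta>1-\eta_0$ may be discarded. For such $x$, fewer than $\eta_0n/2$ positions carry a pattern with odd sum. Let $u$ be the restriction of $w^1+w^2-w^3-w^4$ to these positions. Let $\tilde w$ be obtained from $w^1$ by changing the digits at the positions with pattern $1100$ or $0011$. By \eqref{pattern} there are between $n/5$ and $n/3$ such positions, so $\beta(w^1,\tilde w)\ge1/3$. Checking each pattern gives
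\[
w^1-\tilde w=\tfrac12(w^1+w^2-w^3-w^4-u).
\]
Put $s=\frac12(s^1+s^2-s^3-s^4-u)$, which has at most $\eta_0n$ non-zero entries. Then $P=w^1-\tilde w-s$ is non-zero and $|P(\lambda)|\le2R\delta$. So $w^1$ is one of the $o(2^n)$ exceptional words in (C1), which proves the claim.

\medskip\noindent\textbf{Step 2. Moving part of the tuple.}
Let $Z'$ be what remains of $Z$. Put $h=1$ if $k\le4$, and $h=2$ if $k\ge5$. Call a position $j$ \emph{usable} for $x\in Z'$ if it lies outside the supports of the $s^i$, and
\[
w^1_j=0,\qquad w^{h+1}_j=\dots=w^k_j=1 .
\]
There are at least $cn$ usable positions, for some constant $c>0$. For $k\le4$ this follows from \eqref{pattern} and Step 1. For $k\ge5$ it holds because only $k-1$ words are constrained.

Let $U(y)$ be the set of $j$ such that $y+\lambda^j\in Z'$ and $j$ is usable for $y+\lambda^j$. Then
\begin{equation}\label{usable}
\int\#U(y)\,dy\ge cn\,\L(Z'),
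\end{equation}
and $U(y)$ is empty outside a fixed bounded interval. For $j\in U(y)$ let $(w^{i,j})_{i\le k}$ be the tuple chosen for $y+\lambda^j$. If $i>h$, then $w^{i,j}-\e_j$ is a word in $\N(y+s^i(\lambda),[-R,R])$.

Fix $M$. Outside a set of $y$ of measure $O(1/M)$, each of these windows contains at most $M$ words. For such $y$, divide $U(y)$ into at most $2M^k$ classes according to the tuple $(w^{i,j}-\e_j)_{i>h}$ and the sign of the bias. Let $\xi^j\in\{\pm1\}^n$ have entries $\prod_{i\le h}\chi_l(w^{i,j})$, and use the normalised inner product on $\R^n$. All the $\xi^j$ in one class have inner product at least $\eta/2$ with a single vector in $\{\pm1\}^n$. Applying the Cauchy--Schwarz inequality within each class and then over the classes, we obtain
\begin{equation}\label{bessel}
\big(\eta\,\#U(y)/2\big)^2\le2M^k\sum_{j,j'\in U(y)}|\langle\xi^j,\xi^{j'}\rangle| .
\end{equation}

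Fix $j\ne j'$. The inner product $\langle\xi^j,\xi^{j'}\rangle$ is the bias of the $2h$ words $w^{i,j},w^{i,j'}$ with $i\le h$. They lie in the windows at $y$ with shifts $s^i+\e_j$ and $s^i+\e_{j'}$. The vector $w^{1,j}-s^1-\e_j$ has entry $-1$ at position $j$, whereas each $w^{i,j'}-s^i-\e_{j'}$ is non-negative there. The same is true with $j$ and $j'$ exchanged. So these $2h$ vectors are distinct, except that the two with $i=2$ may coincide when $h=2$. If they do, the bias is $\beta(w^{1,j},w^{1,j'})+O(1/n)$.

Since $2h<k$, the induction hypothesis shows that $|\langle\xi^j,\xi^{j'}\rangle|$ has integral $o(1)$ over $\{y:j,j'\in U(y)\}$, uniformly in $j\ne j'$. With \eqref{bessel} this gives $n^{-1}\int\#U(y)\,dy\le O(1/M)+o(1)$. As $M$ is arbitrary, \eqref{usable} shows that $\L(Z')\to0$.
\end{proof}

Next we show that crowded windows contain few of the points.

\begin{lemma}\label{ui}
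If $W$ is bounded, then $\lim_{M\to\infty}\limsup_{n\to\infty}\int_{\{N>M\}}N(x)\,dx=0$.
\end{lemma}
\begin{proof}
Fix an integer $R\ge\operatorname{diam}W$. Call $w$ balanced if $|\beta(w)|\le1/100$; all but $o(2^n)$ words are balanced. Call two distinct balanced words neighbours if their values differ by at most $R\delta$. By \eqref{mean}, it suffices to show that the proportion of words with at least $M$ neighbours is small when $M$ and $n$ are large. Write $\overline N^R_a$ for $\overline N_a$ formed with the set $[-R,R]$.

Fix $H$. Let $a,b$ be disjoint two-element sets and let $w$ vanish on $a\cup b$. Call $(w,a,b)$ \emph{heavy} if $\overline N^{3R}_a>H$ throughout the interval of radius $R\delta$ about $(w-b)(\lambda)$. The proportion of heavy triples is
\[
\ll\E_a\int_{\{\overline N^{3R}_a>H\}}\overline N^{3R}_a\,dx .
\]
By (C2), its upper limit tends to $0$ as $H\to\infty$. Let $\mathcal G$ be the set of balanced words $w$ that are not exceptional in (C1) for $D=1$, $\eta=1/100$, and for which at most a proportion $1/200$ of the pairs $(a,b)$ give heavy triples. When $H$ and $n$ are large, $\mathcal G$ contains all but an arbitrarily small proportion of the words.

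Let $w\in\mathcal G$ and let $w'$ be a neighbour of $w$. The three biases $\beta(w),\beta(w'),\beta(w,w')$ are at most $1/100$ in absolute value. So for at least $1/100$ of the pairs $(a,b)$, the word $w$ vanishes on $a\cup b$ and $w'$ equals $1$ on $b$. For at least $1/200$ of the pairs, $(w,a,b)$ is moreover not heavy. For each such pair, the word $w^0=w'-b$ satisfies $\overline N^R_a(w^0(\lambda))\le H$, and $w$ is counted in the term indexed by $b$ of this average. Summing over $w^0$ and $a$, we find that the words in $\mathcal G$ have at most $50H2^n$ neighbours in total. Markov's inequality completes the proof.
\end{proof}

For a function $K$ of two positions, the \emph{cut norm} is
\[
\|K\|_\square=\sup_{|u|,|v|\le1}|\E_{i,j}u(i)v(j)K(i,j)| .
\]
It is at most $\E_{i,j}|K|$. Two applications of the Cauchy--Schwarz inequality give
\begin{equation}\label{box}
\|K\|_\square^4\le\E_{i,i',j,j'}K(i,j)K(i',j)K(i,j')K(i',j').
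\end{equation}
From now on $a=\{i,j\}$, and all kernels are set equal to zero when $i=j$.

\begin{lemma}\label{cut}
Let $W$ be as in {\rm(C2)} and put $\Gamma_y(i,j)=N_a(y+a(\lambda))-\tau(y)/4$. Then $\int\|\Gamma_y\|_\square\,dy\to0$.
\end{lemma}
\begin{proof}
Write $\approx$ between functions whose difference has $L^1$ norm $o(1)$ on average over $a$. Most words have about $n/2$ zeros, so \eqref{mean} gives $N_a\approx4\E_bN_{a\cup b}$. Changing the digits in $b$ shows that $N_{a\cup b}(x)$ is the number of words in $\N(x+b(\lambda),W)$ that equal $0$ on $a$ and $1$ on $b$. For $b=\{l,l'\}$ we have $\1[w|_b=0]-\1[w|_b=1]=\frac12(\chi_l(w)+\chi_{l'}(w))$. Therefore
\[
N_a(x)\approx\overline N_a(x)-4\,\E_{l,l'}K_{l,a}(x+\lambda^l+\lambda^{l'}),\qquad K_{l,a}(x)=\sum_{w\in\N(x,W),\ w|_a=0}\chi_l(w).
\]
Coincidences among $i,j,l,l'$ are negligible here, as they have probability $O(1/n)$ and each term has bounded $L^1$ norm.

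Since $a(\lambda)\to0$ for most $a$, condition (C2) and the continuity of translation in $L^1$ give $\overline N_a(y+a(\lambda))\approx\tau(y)/4$. By the translation invariance of $\L$, it remains to prove that
\[
\E_l\int\|K^y_l\|_\square\,dy\to0,\qquad\text{where }K^y_l(i,j)=K_{l,a}(y+a(\lambda)).
\]

By Lemma \ref{ui} we may fix $M$ and replace $K_{l,a}$ by $K_{l,a}\1[N\le M]$. Apply \eqref{box} and average over $l$. For distinct $i,i',j,j'$ the result is a sum of at most $M^4$ biases of four words. There is one word for each of the shifts $s=\{i,j\},\{i',j\},\{i,j'\},\{i',j'\}$, and it vanishes on its shift. The four vectors $w-s$ are distinct, because $w-s$ equals $-1$ exactly on $s$. By Lemma \ref{generic} the sum has integral $o(1)$, uniformly in $i,i',j,j'$. So $\E_l\int\|K_l^y\|_\square^4\,dy\to0$. As $y$ is confined to a bounded interval, H\"older's inequality completes the proof.
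\end{proof}

\begin{proof}[Proof of Proposition \ref{crit}]
By \eqref{mean}, $\|N(\cdot,W)-N(\cdot,W')\|_{L^1}\le\L(W\triangle W')$. So we may assume that $W$ is as in (C2). Let $A_a(x)$ be the number of words in $\N(x,W)$ that equal $1$ on $a$. Changing these two digits gives $A_a(x)=N_a(x-a(\lambda))$. Fix $\zeta\in[0,1)$ and a continuous, compactly supported $g$. We claim that
\begin{equation}\label{stein}
\int g(x)\,\E_a\Big[\zeta^{A_a(x)}\Big(N_a(x)-\frac{\tau(x)}4\Big)\Big]dx\to0 .
\end{equation}
Substituting $x=y+a(\lambda)$, we see that the left side is $\int g(y)\E_{i,j}[\zeta^{N_a(y)}\Gamma_y(i,j)]\,dy+o(1)$. The set $\{y:N(y)>M\}$ has measure $O(1/M)$. By Lemma \ref{ui} and the integrability of $\tau$, its contribution is small when $M$ is large. If $N(y)\le M$, then
\[
\zeta^{N_a(y)}=\prod_{w\in\N(y,W)}\big(1-(1-\zeta)\1[w_i=0]\,\1[w_j=0]\big)
\]
is a sum of at most $2^M$ functions $u(i)v(j)$ with $|u|,|v|\le1$. So Lemma \ref{cut} proves \eqref{stein}.

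Now apply Lemma \ref{generic} with zero shifts, for all $k\le M$. For $x$ with $N(x)\le M$ outside a set of measure $o(1)$, the digits of the words of $\N(x,W)$ at a random position are, up to an error $o(1)$, independent fair bits. With $t=(3+\zeta)/4$ this gives
\[
\E_a\,\zeta^{A_a}=t^N+o(1),\qquad \E_a\,\zeta^{A_a}N_a=\tfrac14Nt^{N-1}+o(1).
\]
Using Lemma \ref{ui} once more, \eqref{stein} becomes
\begin{equation}\label{ode}
\int g\,\big(Nt^{N-1}-\tau t^N\big)\,dx\to0\qquad\text{for all }t\in[3/4,1).
\end{equation}

Take any subsequence along which each $\1[N=k]$ has a weak-$*$ limit $\theta_k$ in $L^\infty$. By \eqref{mean}, $\sum_k\theta_k=1$ almost everywhere. Put $G_x(t)=\sum_k\theta_k(x)t^k$. By \eqref{ode}, for almost every $x$ we have $G_x'=\tau(x)G_x$ on $[3/4,1)$. Since $G_x(1)=1$, it follows that $G_x(t)=e^{\tau(x)(t-1)}$. Hence $\theta_k=e^{-\tau}\tau^k/k!$ for every such subsequence, which is \eqref{poisson}.
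\end{proof}

\section{Proof of Theorem \ref{main}}\label{verify}
It remains to verify (C1) and (C2) for almost every $\lambda$. Fix a compact interval $I\subset(1/2,1)$, and choose $L$ with $2^{L-1}\lambda^L>1$ on $I$. By Theorem \ref{regular} there are sets $E\subset I$, with complement of arbitrarily small measure, on which $\gamma\le1/2$ is fixed and $\|f_\lambda\|_{H^\gamma}$ and each $C_\epsilon$ are bounded. It is enough to work with one such $E$. Implied constants may depend on $I$ and $E$.

We use a large integer $q$ and a small number $\epsilon>0$, with $\epsilon$ chosen after $q$. Divide $I$ into intervals of equal length $\rho\asymp\delta^{1/(q+1)}$. The letter $Q$ always denotes one of these intervals that meets $E$, and we fix $\lambda_Q\in Q\cap E$. Put $\sigma=e^{-\epsilon n}$, and let $\ell$ be the least integer with $\lambda_Q^\ell\le\sigma$. We always take $\epsilon$ so small that $\rho\le\sigma^3$. A polynomial $P$ is \emph{tangent} at $\lambda$ if
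\[
|P(\lambda)|\le n\delta\quad\text{and}\quad|\partial P(\lambda)|\le\sigma .
\]
Pairs of words that are not tangent can be handled by integrating over $\lambda$. So we begin by showing that tangencies are rare.

\subsection{Tangencies}
Write $J_\lambda(v)=(v(\lambda),\partial v(\lambda))$. The proof of the next lemma uses the counting argument of Erd\H{o}s and Kahane \cite{Erd,Kah}.

\begin{lemma}\label{jets}
There is $c_0>0$ such that for all $\lambda\in E$, all $m\ge1$ and every ball $B\subset\R^2$ of radius $r=\lambda^m$,
\[
4^{-m}\#\{(v,v')\in\Sigma_m^2:J_\lambda(v)-J_\lambda(v')\in B\}\ll r^{1+c_0}.
\]
\end{lemma}
\begin{proof}
By the usual Fourier majorant inequality, the left side is
\begin{equation}\label{esseen}
\ll r^2\int_{[-1/r,1/r]^2}\prod_{j<m}\cos^2(\pi y_j)\,d\xi_1d\xi_2,\qquad y_j=\xi_1\lambda^j+\xi_2j\lambda^{j-1}.
\end{equation}
The product over $L\nmid j$ is the characteristic function of $J_\lambda(P)$, where $P$ is the difference of two independent random words supported on these positions. Majorise the indicator of $[-1,1]$ by a non-negative function with compactly supported Fourier transform. Then for each $\xi_2$ and each $\epsilon'>0$, Theorem \ref{regular} gives
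\begin{equation}\label{slice}
\int_{-1/r}^{1/r}\prod_{j<m,\ L\nmid j}\cos^2(\pi y_j)\,d\xi_1\ll r^{-1}\,\mathbb P(|P(\lambda)|\ll r)\ll_{\epsilon'}r^{-\epsilon'}.
\end{equation}

Put $z_i=y_{iL}$ for $0\le i<m/L$, and $\alpha=\lambda^{-L}$. Then $z_{i-1}=2\alpha z_i-\alpha^2z_{i+1}$. Let $k_i$ be the integer nearest to $z_i$, and call $i$ irregular if $|z_i-k_i|\ge\frac12(1+\alpha)^{-2}$. Given $k_i$ and $k_{i+1}$, there are $O(1)$ possibilities for $k_{i-1}$, and only one if none of $i-1,i,i+1$ is irregular. The last two $k_i$ are $O(m)$, and $(k_0,k_1)$ determines $(\xi_1,\xi_2)$ up to a bounded error. So for a small constant $\kappa>0$, the frequencies with at most $\kappa m$ irregular indices form a set of area $O(r^{-1/2})$.

For all other frequencies $\prod_i\cos^2(\pi z_i)\le r^{c}$ for some $c>0$. Taking $\epsilon'=c/2$ in \eqref{slice}, we see that \eqref{esseen} is $O(r^{3/2}+r^{1+c/2})$.
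\end{proof}

\begin{lemma}\label{tangent}
Let $q$ be sufficiently large in terms of $I$, and let $D\ge1$ and $\eta_1\in(0,1)$. For every sufficiently small $\epsilon$ there is $c>0$ such that the following holds for large $n$, every $Q$ and every $s\in[-D,D]^n$. The proportion of $(\lambda,w)\in Q\times\Sigma_n$ for which $w-w'-s$ is tangent at $\lambda$, for some $w'$ differing from $w$ in at least $\eta_1n$ positions, is at most $e^{-cn}$.
\end{lemma}
\begin{proof}
Put $m=n-\ell$ and $d=\lceil\theta\epsilon n\rceil$, where $\theta>0$ satisfies $(32/\eta_1)^\theta\le e^{c_0/4q}$. Let $\P$ be the set of vectors $u-a$, where $u\in\Sigma_m$ and $a$ is a set of $d$ positions on which $u$ vanishes. The vector $u-a$ determines $u$ and $a$, so $\#\P=2^{m-d}\binom md$. We have $\ell+d\ll\epsilon n$ and $\binom md\ge(3\theta\epsilon)^{-\theta\epsilon n}$. Hence $\#\P\ge2^n$ when $\epsilon$ is small.

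\medskip\noindent\textbf{Step 1. The values of the elements of $\P$ are spread out.}
Put $\Delta=n^2\delta/\sigma$. For $p\in\P$ let $\tilde p$ be the Taylor polynomial of degree $q$ of $t\mapsto p(\lambda_Q+\rho t)$. Its coefficients are bounded, and the Taylor error on $Q$ is $O(\rho^{q+1})=o(\Delta)$. Let $\mu$ be the law of $\tilde p$ for uniformly distributed $p$. We claim that
\begin{equation}\label{nonconc}
\mu(B)\le2^de^{o(n)}r\qquad\text{for every ball $B$ of radius }r\ge\Delta .
\end{equation}
Given $a$, the law of $u$ is at most $2^d$ times the uniform law on $\Sigma_m$. If $r\ge\lambda_Q^m$, the claim follows by applying Theorem \ref{regular} to the constant coefficient $p(\lambda_Q)$.

Suppose $r<\lambda_Q^m$. Take $K$ from Lemma \ref{order} with $D=2$, and assume $q\ge K$. If $\tilde p_1,\tilde p_2\in B$, then the derivatives of $p_1-p_2$ at $\lambda_Q$ of orders $0,\dots,K$ are $O(r\rho^{-K})$. So all $p$ with $\tilde p\in B$ share their first $j$ entries, where $\lambda_Q^j\ll n^Kr\rho^{-K}$. If $j\ge m$, then $\mu(B)\le1/\#\P\le r$. Otherwise, with $\varsigma=\log2/\log(1/\lambda_Q)>1$,
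\[
\mu(B)\le2^{d-j}\ll2^d(n^Kr\rho^{-K})^{\varsigma}\le2^dr\,(n/\rho)^{K\varsigma}(2\lambda_Q)^{-m}.
\]
This is $O(2^dr)$ when $q$ is large, since $m\ge n/2$. So \eqref{nonconc} holds.

Put $H=\sigma^{-c_0/2}$. Call $p$ \emph{heavy} at $\lambda$ if more than $H\Delta\#\P$ elements $p_1\in\P$ satisfy $|p_1(\lambda)-p(\lambda)|\le\Delta$. Apply Lemma \ref{zahlmeasure} at scale $3\Delta$ and use Chebyshev's inequality. We find that the proportion of heavy pairs $(\lambda,p)\in Q\times\P$ is at most
\begin{equation}\label{heavy}
4^de^{o(n)}H^{-1/q}.
\end{equation}

\medskip\noindent\textbf{Step 2. Counting tangencies.}
Fix $\lambda\in Q$. For each word $w$ as in the statement, choose one corresponding $w'$. Complementing all digits and changing the sign of $s$ preserves tangency. So at the cost of a factor $2$, we may consider only those $w$ for which there are at least $\eta_1n/4$ positions $j\ge\ell$ with $w_j=0$ and $w'_j=1$. Each such $w$ gives at least $(\eta_1/8)^d\binom md$ sets $a$ consisting of $d$ of these positions.

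For each pair $(w,a)$, write $w-a$ as the concatenation of $v\in\Sigma_\ell$ and $p\in\P$, and put $w^0=w'-a\in\Sigma_n$. The pair $(v,p)$ determines $(w,a)$. So the number of $(w,a)$ for which $p$ is heavy is at most $2^\ell$ times the number of heavy $p$.

Now consider the other pairs. Let $v^0$ consist of the first $\ell$ digits of $w^0$. Since $w-w'-s=(w-a)-w^0-s$ is tangent at $\lambda$,
\[
|J_{\lambda_Q}(v)-J_{\lambda_Q}(v^0)-J_{\lambda_Q}(s)|\ll n\sigma,\qquad |v(\lambda)+\lambda^\ell p(\lambda)-w^0(\lambda)-s(\lambda)|\le n\delta .
\]
By Lemma \ref{jets}, the first inequality leaves $O(n^22^{n+\ell}\sigma^{1+c_0})$ choices of $(w^0,v)$. For each of them, the second confines $p(\lambda)$ to an interval of length less than $\Delta$. That interval contains the values of at most $H\Delta\#\P$ elements that are not heavy. Hence there are $O(n^4\sigma^{c_0/2}2^\ell\#\P)$ such pairs $(w,a)$.

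Finally, $2^\ell\#\P\le2^n\binom md$. Averaging over $\lambda$ and using \eqref{heavy}, we see that the proportion in the statement is at most
\[
(32/\eta_1)^d\,e^{o(n)}\sigma^{c_0/2q}\le e^{-c_0\epsilon n/4q+o(n)}.\qedhere
\]
\end{proof}

\subsection{The first condition}
\begin{prop}\label{C1}
Almost every $\lambda\in E$ satisfies {\rm(C1)}.
\end{prop}
\begin{proof}
It suffices to treat one integer $D$ and one rational $\eta$. Take $\eta_1$ from Lemma \ref{order} for $D+1$. Outside an exponentially small set of $\lambda$, any $w,w',s$ that violate (C1) with $\eta_0\le\eta_1$ are such that $w$ and $w'$ differ in at least $\eta_1n$ positions.

Fix $s$, and measure sets of pairs $(\lambda,w)\in E\times\Sigma_n$ by the product of $\L$ and the uniform probability. By Lemma \ref{tangent}, the pairs for which some such $P=w-w'-s$ is tangent have measure at most $e^{-cn}$.

A polynomial $P$ has at most $n$ intervals of monotonicity. So the set where $|P|\le n\delta$ and $|\partial P|>\sigma$ has measure at most $2n^2\delta/\sigma$. By Hoeffding's inequality there are at most $2\cdot4^ne^{-\eta^2n/2}$ pairs of words with $|\beta(w,w')|>\eta$. The remaining violations therefore have measure at most $4n^2e^{(\epsilon-\eta^2/2)n}$.

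Take $\epsilon<\eta^2/4$. Then both bounds are exponentially small, uniformly in $s$. They remain so after summing over $s$, provided $\eta_0$ is small enough. Markov's inequality and the Borel--Cantelli lemma complete the proof.
\end{proof}

\subsection{The second condition}
\begin{prop}\label{C2}
Almost every $\lambda\in E$ satisfies {\rm(C2)}.
\end{prop}
\begin{proof}
Fix $W$ with $\L(W)>0$ and a rational $\kappa\in(0,1/2)$. Call a position \emph{late} if it is at least $\kappa n$. Restricting $a$ and $b$ to late positions changes the quantity in (C2) by $O(\kappa)$. So it suffices to prove (C2) with this restriction. Choose $q$ so large that also $\lambda^{\kappa n}\le\rho^2$ on $I$.

Fix a late $a$. Let $\Y$ be the set of vectors $w-b$, where $b$ is a late two-element set disjoint from $a$, and $w$ vanishes on $a\cup b$. The vector $w-b$ determines $w$ and $b$, so $\#\Y\asymp n^22^n$. The restricted version of $4\overline N_a/\L(W)$ is
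\[
\Phi(x)=\frac{\#\{y\in\Y:y(\lambda)\in x+\delta W\}}{\delta\,\L(W)\,\#\Y}.
\]
Write $\Phi=\Phi_0+\Phi_1$, where $\Phi_1$ counts those $y$ for which $y-y'$ is tangent at $\lambda$ for some $y'\in\Y\setminus\{y\}$. Apply Lemma \ref{order}(2), and Lemma \ref{tangent} for each of the $O(n^4)$ shifts $s=b-b'$. This gives, for some $c>0$,
\begin{equation}\label{phi1}
\sum_Q\int_Q\|\Phi_1\|_{L^1}\,d\lambda\ll e^{-cn}.
\end{equation}

\medskip\noindent\textbf{Step 1. The second moment.}
Fix $Q$ and write $f=f_{\lambda_Q}$. Let $\Psi$ be the probability density $z\mapsto(\delta\L(W))^{-2}\L(\delta W\cap(z+\delta W))$. Let $y,y'$ be independent and uniform in $\Y$, and put $P=y-y'$. The terms with $y=y'$ contribute $O(n^{-2})$ to $\|\Phi_0\|_{L^2}^2$. Hence
\begin{equation}\label{second}
\|\Phi_0\|_{L^2}^2\le O(n^{-2})+\E_{y,y'}\,\Psi(P(\lambda))\,\1[|\partial P(\lambda)|>\sigma].
\end{equation}
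The entries of $y$ before position $\kappa n$ are independent fair digits. Continuing them independently, we obtain $Y$ with law $\nu_{\lambda_Q}$ and $y(\lambda_Q)=Y+O(\rho^2)$. Define $Y'$ from $y'$ in the same way.

Take $\epsilon$ so small that $3\ell<\kappa n$, and condition on the first $3\ell$ digits $v,v'$ of $y,y'$. Put $\alpha=\partial(v-v')(\lambda_Q)$. Then $\partial P=\alpha+O(\sigma^2)$ on $Q$. So only prefixes with $|\alpha|\ge\sigma/2$ contribute to \eqref{second}. For these, a change of variables gives
\[
\int_Q\Psi(P(\lambda))\,d\lambda\le\frac{1+O(\sigma)}{|\alpha|}.
\]
Moreover, the integral vanishes unless $Y-Y'$ lies within $O(\sigma^2\rho)$ of the interval $-\alpha(Q-\lambda_Q)$. This confines $Y-Y'$ to an interval of length $(1+O(\sigma))|\alpha|\rho$, which depends only on $v,v'$ and lies within $O(\rho)$ of the origin.

Given $v$, the density of $Y$ is a copy of $f$ rescaled by $\lambda_Q^{3\ell}$, so its $H^\gamma$ norm is $O(\sigma^{-3})$. By the Cauchy--Schwarz inequality, the conditional density $\psi_{v,v'}$ of $Y-Y'$ satisfies
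\[
|\psi_{v,v'}(z)-\psi_{v,v'}(0)|\ll\sigma^{-6}|z|^\gamma .
\]
Also $\E_{v,v'}\psi_{v,v'}(0)=\|f\|_{L^2}^2$. If $\epsilon$ is so small that $\sigma^{-6}\rho^\gamma\le\sigma$, we conclude that
\begin{equation}\label{average}
\frac1\rho\int_Q\|\Phi_0\|_{L^2}^2\,d\lambda\le\|f\|_{L^2}^2+O(n^{-2}).
\end{equation}

\medskip\noindent\textbf{Step 2. Comparison with the density.}
Put $r=\rho^{1/3}$. Let $\varphi_r$ be a smooth, compactly supported approximate identity at scale $r$, and set $h_Q=f*\varphi_r$. By Theorem \ref{regular}, $\|h_Q\|_\infty\le e^{o(n)}$ and $\|h_Q-f\|_{L^2}\ll r^\gamma$. The Lipschitz constant of $h_Q$ is $O(r^{-2})$, and $y(\lambda)=Y+O(\rho)$ for $\lambda\in Q$. Therefore $\langle\Phi,h_Q\rangle=\langle f,h_Q\rangle+O(r)$. Expanding the square gives
\[
\|\Phi_0-h_Q\|_{L^2}^2=\|\Phi_0\|_{L^2}^2-\|f\|_{L^2}^2+\|f-h_Q\|_{L^2}^2+2\langle\Phi_1,h_Q\rangle+O(r).
\]
By \eqref{phi1} and \eqref{average},
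\[
\sum_Q\int_Q\big(\|\Phi_0-h_Q\|_{L^2}^2+\|\Phi_1\|_{L^1}\big)\,d\lambda\ll n^{-2},
\]
uniformly in $a$. This bound is summable in $n$, and all the functions involved are supported in a fixed bounded interval. Hence for almost every $\lambda\in E$ we have $\E_a\|\Phi-h_Q\|_{L^1}\to0$, where $Q$ is the interval containing $\lambda$. Finally, $\|h_Q-f_\lambda*\varphi_r\|_\infty\ll\rho r^{-2}=r$. So $h_Q\to f_\lambda$ in $L^1$, and (C2) follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Combine Propositions \ref{crit}, \ref{C1} and \ref{C2}. Countably many of the sets $E$ cover almost all of $(1/2,1)$.
\end{proof}

\section{Proofs of Theorems \ref{spacings} and \ref{targets}}\label{last}
Fix $\lambda$ satisfying Theorem \ref{main}, and write $f=f_\lambda$ and $F=F_\lambda$.

\begin{proof}[Proof of Theorem \ref{spacings}]
Put $s_i=2^n(F(x_{i+1})-F(x_i))$. Let $V_n(t)$ be the measure of the set of $u\in[0,1]$ such that $(u,u+t\delta]$ contains no $F(x_i)$. Since $F(x_1)=0$ and $F(x_{2^n})\to1$,
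\[
V_n(t)=\delta\sum_i\max(s_i-t,0)+o(1).
\]

Substitute $u=F(x)$, so that $du=f(x)\,dx$. Suppose $x$ is a Lebesgue point of $f$ and $0<c_1<f(x)<c_2$. For large $n$, the event defining $V_n(t)$ is implied by $N(x,(0,t/c_1])=0$, and implies $N(x,(0,t/c_2])=0$. Partition $\{f>0\}$ into sets on which $f$ varies by a factor close to $1$. Apply \eqref{poisson} with $k=0$, taking $g$ to be the restriction of $f$ to each set in turn. Refining the partition, we obtain $V_n(t)\to\int fe^{-t}\,dx=e^{-t}$.

The convex functions $t\mapsto\delta\sum_i\max(s_i-t,0)$ thus converge pointwise to $e^{-t}$. Hence their right derivatives $-\delta\#\{i:s_i>t\}$ converge to $-e^{-t}$ for every $t>0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{targets}]
Since $T_w(x)=\lambda^{-n}(x-w(\lambda))$, the two counts are
\[
N_n(x-\lambda^ny_n,-W)\quad\text{and}\quad N_n((1-\lambda^n)x,-W).
\]
Changing variables in the integral replaces $g$ by a translate or a dilate which converges to $g$ in $L^1$. So both limits follow from \eqref{poisson}. For the last assertion take $W=[-t,t]$, $k=0$ and $g=\1_X$, and pass to complements in $X$.
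\end{proof}

\begin{thebibliography}{99}
\bibitem{Bak1} S. Baker, \emph{Approximation properties of $\beta$-expansions}, Acta Arith. 168 (2015).
\bibitem{Bak2} S. Baker, \emph{Overlapping iterated function systems from the perspective of metric number theory}, Mem. Amer. Math. Soc. 287 (2023).
\bibitem{BK} S. Baker and H. Koivusalo, \emph{Quantitative recurrence and the shrinking target problem for overlapping iterated function systems}, arXiv preprint (2023).
\bibitem{BS} I. Benjamini and B. Solomyak, \emph{Spacings and pair correlations for finite Bernoulli convolutions}, Nonlinearity 22 (2009).
\bibitem{BCMN} C. Borgs, J. Chayes, S. Mertens and C. Nair, \emph{Proof of the local REM conjecture for number partitioning I}, Random Structures Algorithms 34 (2009).
\bibitem{Chen} L. H. Y. Chen, \emph{Poisson approximation for dependent trials}, Ann. Probab. 3 (1975).
\bibitem{CGW} F. R. K. Chung, R. L. Graham and R. M. Wilson, \emph{Quasi-random graphs}, Combinatorica 9 (1989).
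\bibitem{Erd} P. Erd\H{o}s, \emph{On the smoothness properties of a family of Bernoulli convolutions}, Amer. J. Math. 62 (1940).
\bibitem{Gar} A. M. Garsia, \emph{Arithmetic properties of Bernoulli convolutions}, Trans. Amer. Math. Soc. 102 (1962).
\bibitem{Kah} J.-P. Kahane, \emph{Sur la distribution de certaines s\'eries al\'eatoires}, Bull. Soc. Math. France, M\'em. 25 (1971).
\bibitem{Kal} O. Kallenberg, \emph{Random Measures, Theory and Applications}, Springer, 2017.
\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000).
\bibitem{RS} Z. Rudnick and P. Sarnak, \emph{The pair correlation function of fractional parts of polynomials}, Comm. Math. Phys. 194 (1998).
\bibitem{RZ} Z. Rudnick and A. Zaharescu, \emph{The distribution of spacings between fractional parts of lacunary sequences}, Forum Math. 14 (2002).
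\bibitem{Shm} P. Shmerkin, \emph{On Furstenberg's intersection conjecture, self-similar measures, and the $L^q$ norms of convolutions}, Ann. of Math. 189 (2019).
\bibitem{Sol} B. Solomyak, \emph{On the random series $\sum\pm\lambda^n$ (an Erd\H{o}s problem)}, Ann. of Math. 142 (1995).
\bibitem{Zahl} J. Zahl, \emph{On maximal functions associated to families of curves in the plane}, arXiv:2307.05894.
\end{thebibliography}

\end{document}
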